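\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{plain}

\newcommand{\sm}{\mathsf{SimpleMixing}}
\newcommand{\sd}{\mathsf{SelfDual}}
\newcommand{\chain}{\mathsf{Chain}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bp}{\boldsymbol p}
\DeclareMathOperator{\supp}{supp}

\title{The $1-2/k$ Threshold for Approximate Nash Equilibria\\
in $k$-Player Extensive-Form Games}
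\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1-1/k)$-approximate Nash equilibrium of a $k$-player game can be
found by best responses and mixing alone. How far the coefficient of
$1/k$ can be raised in polynomial time is a basic open question about
multiplayer games. We settle it for extensive-form games with perfect
recall: the optimal coefficient is $2$.
For every fixed $k\ge3$ and $\epsilon<1-2/k$, finding an
$\epsilon$-approximate equilibrium is $\PPAD$-hard, even if every
outcome has exactly two winners. A deterministic polynomial-time
algorithm attains $1-2/k+\delta$ whenever the payoffs sum to at least
two, and comes within a further $2^{1-k}/k$ of this value on all games.
In particular, the threshold for three-player games with a single loser
is exactly $1/3$.
The algorithm extends the idea, used by Li and Li for bimatrix games,
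of feeding the dual strategy of one linear program into the next.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Every finite game has a \emph{Nash equilibrium} (NE), a profile of
randomized strategies from which nobody gains by deviating
alone~\cite{nash1951}. Finding one is $\PPAD$-hard already for two
players~\cite{daskalakis2009,chen2009}. This has directed attention to
\emph{$\epsilon$-approximate Nash equilibria} ($\epsilon$-NE), in which
payoffs lie in $[0,1]$ and no deviation gains more than $\epsilon$.
For a class of games, the goal is to locate the \emph{threshold}: the
value of $\epsilon$ at which the problem passes from hard to tractable.

For two players, the descent method of Tsaknakis and
Spirakis~\cite{ts2008} gave $0.3393+\delta$, and Deligkas, Fasoulakis,
and Markakis~\cite{dfm2023} lowered this to $1/3+\delta$. Li and
Li~\cite{lili2026} recently reached about $0.30954+\delta$.
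Throughout, $\delta>0$ is an arbitrarily small constant.
Progress for $k\ge3$ players has been slower. The classical guarantee
is $1-1/k$~\cite{bgr2008,hemon2008}, and $1/2+\delta$ is known for
three players~\cite{legone2026}. Starting from a better algorithm for a
fixed number of players and adding the others one at a time leaves the
coefficient of $1/k$ unchanged. Tang, Ding, and Fang~\cite{tang2026}
broke this pattern. For normal-form games they obtain $1-\sigma/k$ for
every $\sigma<\sigma_\star\approx1.5867$ and all sufficiently large $k$.

The lower bounds are far less precise. Deligkas, Fearnley, Savani, and
Spirakis~\cite{dfss2017} noted that no guarantee below one, independent
of $k$, was known. Deng, Li, Wang, and Zhang~\cite{deng2026} ruled out
such a guarantee under the exponential-time hypothesis for $\PPAD$, by
amplifying the small constant of Rubinstein~\cite{rubinstein2016}.
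As pointed out in~\cite{tang2026}, this leaves open how much $1-1/k$ can
be improved. We know of no fixed $k\ge3$ for which a lower bound comes
close to an algorithm.

In this paper we answer the question for extensive-form games, the
standard model of sequential play with imperfect information.
A game is a \emph{two-winner game} if every outcome pays $1$ to exactly
two players and $0$ to the others.

\begin{theorem}
\label{thm:main}
Fix $k\ge3$, and consider $k$-player extensive-form games with perfect
recall and rational payoffs in $[0,1]$, given by their game trees.
\begin{enumerate}
\item[\textup{(a)}] For every fixed $0\le\epsilon<1-2/k$, computing an
$\epsilon$-NE is $\PPAD$-hard, even for two-winner games.
\item[\textup{(b)}] For every fixed $\delta>0$, a deterministic
polynomial-time algorithm computes a $(1-2/k+\delta)$-NE of every game
whose payoffs sum to at least two at each outcome.
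\item[\textup{(c)}] On an arbitrary game, the same algorithm computes a
$(1-2/k+2^{1-k}/k+\delta)$-NE.
\end{enumerate}
\end{theorem}

Parts~(a) and~(b) give the exact threshold $1-2/k$ for two-winner games,
for every $k\ge3$. For three players these are the constant-sum games
with one loser, and the threshold is $1/3$.
Parts~(a) and~(c) place the threshold for unrestricted games in an
interval of length $2^{1-k}/k$. This interval is $[1/3,5/12]$ for
$k=3$ and is shorter than $0.0002$ for $k=10$.
Hence every coefficient $\sigma<2$ is attainable for large $k$, and no
coefficient $\sigma>2$ is attainable unless $\PPAD$ is solvable in
polynomial time.

Our algorithm starts from the key step of Li and Li~\cite{lili2026}.
They freeze a strategy, solve the resulting linear program (LP), and use
its \emph{dual strategy} as the input of another LP. Each dual strategy
satisfies an inequality against all comparison strategies, including
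ones that are constructed later. We build a long chain of such
strategies and let each player draw one of them independently.
The inequalities control the payoffs of the \emph{two} players with the
latest draws, which is the source of the term $2/k$.
The reduction shows that a third player cannot be served in the same way.

\paragraph{Relation to earlier work.}
Several ingredients are borrowed.
Comparing the rounds that players draw from an averaged sequence is
Conitzer's argument for fictitious play~\cite{conitzer2009}, and
auxiliary zero-sum games appear in~\cite{bbm2010}.
Tang, Ding, and Fang~\cite{tang2026} also reuse dual certificates over
many rounds and count events in which at most one opponent moves.
Choosing welfare weights by a fixed point goes back to
Negishi~\cite{negishi1960}.
The lower bound uses the kibitzer of Borgs et al.~\cite{borgs2010},
whose repeated form was applied to sparse correlated equilibria
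in~\cite{foster2023,aksz2024,peng2024}. A single round of our game is
essentially the gadget of Peng and Rubinstein~\cite{peng2024}.
Playing off a small total payoff against a large deviation payoff is the
principle behind~\cite{feder2007,deng2026}.
Our addition is an elimination tournament that turns the kibitzer's
small advantage into the sharp constant.

\paragraph{Scope.}
The papers~\cite{dfss2017,deng2026,tang2026} raise their questions for
games given by payoff tables. Tables are a special case of trees, so
parts~(b) and~(c) apply to them. Part~(a) needs the tree representation,
and we do not prove a matching lower bound for tables. The degree of our
running time depends on $k$ and $\delta$, whereas the algorithm
of~\cite{tang2026} also allows $k$ to be part of the input.

\section{Preliminaries}
\label{sec:preliminaries}

This section fixes the model and rewrites regret in the form used by the
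analysis. We write $[k]=\{1,\ldots,k\}$ and let $\Delta_k$ be the set of
probability vectors on $[k]$. The support of $\rho\in\Delta_k$ is
$\supp(\rho)$.

An \emph{extensive-form game} is a finite tree whose internal nodes
belong to chance or to one of $k$ players. Each player's nodes are
partitioned into information sets. We assume perfect recall. A
\emph{behavior strategy} assigns a distribution over actions to each
information set of a player. A leaf $\omega$ carries payoffs
$U_i(\omega)\in[0,1]$, and $\pi(\omega)$ is the product of the chance
probabilities on its path. All data are rational.

We use the \emph{sequence form}~\cite{vonstengel1996,kmvs1996}.
It represents the strategies of player $i$ by a polytope
$X^i\subseteq[0,1]^{d_i}$, with one coordinate for each of her action
sequences. Behavior strategies and points of $X^i$ can be converted into
one another in polynomial time without changing the outcome distribution
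against any opponents. The product $X=X^1\times\cdots\times X^k$ has a
polynomial-size description $X=\{\bx\ge0:B\bx=g\}$.
Let $n$ be the maximum of the input length, the number of leaves, and
$\sum_id_i$.

Superscripts identify players and subscripts identify rounds. A profile
is $\bx=(x^1,\ldots,x^k)$. We write $\bx^{-i}$ for the profile without
player $i$, and $\bx^{-ij}$ for the profile without $i$ and $j$.
Let $x^j[\omega]$ be the coordinate of $x^j$ indexed by player $j$'s
sequence on the path to $\omega$. The \emph{payoff} and the \emph{loss}
of player $i$ are
\begin{equation}
 u_i(\bx)=\sum_\omega\pi(\omega)U_i(\omega)\prod_{j\in[k]}x^j[\omega],
 \qquad
 \ell_i(\bx)=\sum_\omega\pi(\omega)\bigl(1-U_i(\omega)\bigr)
       \prod_{j\in[k]}x^j[\omega].
 \label{eq:payoffs}
\end{equation}
These formulas are linear in each $x^j$, and we also apply them to
vectors outside $X^j$. On $X$, both functions are nonnegative and
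$u_i+\ell_i=1$.

The \emph{regret} of player $i$ is
$f_i(\bx)=\max_{b^i\in X^i}u_i(b^i,\bx^{-i})-u_i(\bx)$.
A profile is an $\epsilon$-NE if $f(\bx)=\max_if_i(\bx)$ is at most
$\epsilon$. Regrets can be computed by linear programming.
As in~\cite{tang2026}, we work with the \emph{satisfaction}
\begin{equation}
 h_i(\bx)=1-f_i(\bx)=u_i(\bx)+\min_{b^i\in X^i}\ell_i(b^i,\bx^{-i}).
 \label{eq:satisfaction}
\end{equation}
Thus a player is satisfied if her payoff is high or if even her best
response has a high loss. Each summand in~\eqref{eq:payoffs} is a product
of $k$ coordinates in $[0,1]$ with a coefficient in $[0,1]$. Hence
\begin{equation}
 \forall\bx,\bx'\in X,\quad
 |h_i(\bx)-h_i(\bx')|\le2kn\|\bx-\bx'\|_\infty.
 \label{eq:lipschitz}
\end{equation}

\section{The dual-strategy method}
\label{sec:method}

We recall the step of~\cite{lili2026} on which we build, and describe
informally how it must change for $k$ players. The proofs do not depend
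on this section.

In a bimatrix game, the operation $\sm$~\cite{automating2025} freezes a
row strategy $x^1$ and finds a column strategy $x^2$ minimizing
$f(x^1,x^2)$. This is an LP. Its dual yields a row strategy $y^1$ and a
weight $\lambda\in[0,1]$ such that every column strategy $b^2$ satisfies
\[
 \lambda\bigl[u_1(y^1,b^2)-u_1(x^1,b^2)\bigr]+(1-\lambda)f_2(x^1,b^2)
 \ge f(x^1,x^2).
\]
Li and Li call $\sm$ again on $y^1$. They then \emph{instantiate} the
inequalities of several calls at a common strategy and add them so that
an unknown payoff cancels.

Now suppose that $k$ players draw independently from a sequence of
profiles, each of which best responds to the average of its
predecessors. The player with the latest draw faces strategies that she
has anticipated. Each player is in this position with probability about
$1/k$, which suggests the classical guarantee.

The player with the second-latest draw faces $k-2$ earlier strategies
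and one later strategy. Once the earlier strategies are frozen, her loss
is bilinear in her own strategy and the later one. An LP can therefore
certify a bound against a strategy that is not yet known. We choose the
LP to be its own dual, so that a single profile serves as the new
strategy and as the certificate. We then instantiate all certificates at
the best response to the final output. The unknown payoffs cancel in
their sum.

\section{The algorithm}
\label{sec:algorithm}

The algorithm has two building blocks. The first solves one self-dual
program, and the second links these programs for a given weighting of
the players. The complete algorithm searches over the weights.
Fix a rational $\delta\in(0,1)$ and set
\begin{equation}
 T=\lceil4k^2/\delta\rceil,\qquad \eta=\frac{\delta}{4k},\qquad
 \mu=\frac{\delta}{4n}.
 \label{eq:parameters}
\end{equation}

\subsection{\texorpdfstring{$\sd$}{SelfDual}}
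\label{sec:selfdual}

Call $\Phi:X\times X\to\mathbb R$ a \emph{skew form} if
\[
 \Phi(\by,\bb)=\by^{\mathsf T}S\bb+a^{\mathsf T}(\by-\bb)
\]
for a vector $a$ and a matrix $S=-S^{\mathsf T}$. Then
$\Phi(\by,\bb)=-\Phi(\bb,\by)$, so $\Phi$ defines a symmetric zero-sum
game. The LP $\min_{\by}\max_{\bb}\Phi(\by,\bb)$ has value zero, and its
primal and dual optimal strategies coincide. We add a small quadratic
term so that the solution depends continuously on $\Phi$.

\begin{lemma}[The self-dual block]
\label{lem:selfdual}
For every skew form $\Phi$, exactly one $\by\in X$ satisfies
\begin{equation}
 \forall\bb\in X,\quad\Phi(\by,\bb)\le\mu\langle\by,\bb-\by\rangle.
 \label{eq:selfdual}
\end{equation}
We denote it by $\sd(\Phi)$. For rational $\Phi$, it is rational and
computable in polynomial time. For any two skew forms,
\begin{equation}
 \mu\|\sd(\Phi)-\sd(\Phi')\|_2^2\le\max_{X\times X}|\Phi-\Phi'|.
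 \label{eq:stability}
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:selfdual}.

\subsection{\texorpdfstring{$\chain$}{Chain}}
\label{sec:chain}

The input of $\chain$ is a weight vector $\rho\in\Delta_k$. Define the
\emph{participation} of player $j$ by
\[
 w_j=\min\{1,\rho_j/\eta\}.
\]
A player of weight zero will not move at all, while a player of weight at
least $\eta$ participates fully. Let $\by_0\in X$ represent uniform play
at every information set. The block constructs profiles
$\by_1,\ldots,\by_T\in X$ in order. After round $t\ge0$, the
\emph{prefix} $\bp_t$ is given by
\begin{equation}
 p_t^j=(1-w_j)y_0^j+\frac{w_j}{T}\sum_{s=1}^ty_s^j.
 \label{eq:prefix}
\end{equation}
The coefficients sum to one when $t=T$, so $\bp_T\in X$.

For $\bb,\bz\in X$ and $t\in[T]$, define
\begin{align}
 L_0(\bb)&=\sum_i\rho_iw_i\,\ell_i(b^i,\bp_0^{-i}),\notag\\
 L_t(\bb,\bz)&=\sum_i\rho_iw_i\sum_{j\ne i}\frac{w_j}{T}\,
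        \ell_i(b^i,z^j,\bp_{t-1}^{-ij}).
 \label{eq:L}
\end{align}
In each term of $L_t$, one player uses $\bb$, one opponent uses $\bz$,
and the other $k-2$ players are frozen at the prefix. Thus $L_t$ is
bilinear. For $t\ge0$, the linear function
\begin{equation}
 W_t(\bb)=L_0(\bb)+\sum_{s=1}^t
       \bigl[L_s(\bb,\by_s)+L_s(\by_s,\bb)\bigr]
 \label{eq:W}
\end{equation}
adds the losses that $\bb$ suffers against the first $t$ rounds to those
it inflicts on them. Round $t$ computes $\by_t=\sd(\Phi_t)$ for the skew
form
\begin{equation}
 \Phi_t(\by,\bb)=(T-t)\bigl[L_t(\by,\bb)-L_t(\bb,\by)\bigr]
       +W_{t-1}(\by)-W_{t-1}(\bb).
 \label{eq:Phi}
\end{equation}
This form depends only on $\rho$ and on earlier rounds. The output is
$\chain(\rho)=\bp_T$. The definition also makes sense for irrational
$\rho$, which we use only in the analysis.

\subsection{Complete algorithm}
\label{sec:complete}

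Algorithm~\ref{alg:main} runs $\chain$ on a grid of weights and keeps the
best profile. The grid is determined by
\begin{equation}
 \Lambda=\frac{12k^3n}{\mu},\qquad
 Q=\left\lceil\frac1\eta\left(\frac{16kn\Lambda}{\delta}\right)^{2^T}
   \right\rceil.
 \label{eq:grid}
\end{equation}

\begin{algorithm}[htbp]
\caption{The algorithm for $k$-player extensive-form games}
\label{alg:main}
\begin{algorithmic}[1]
 \Require A game tree with perfect recall and rational payoffs in $[0,1]$.
 \For{every $\rho\in\Delta_k$ whose entries are multiples of $1/Q$}
   \For{$t=1,\ldots,T$}
     \State $\by_t=\sd(\Phi_t)$, with $\Phi_t$ given by~\eqref{eq:Phi}
   \EndFor
   \State Record the candidate $\chain(\rho)=\bp_T$
 \EndFor
 \State \Return a candidate $\bx_{\mathrm{out}}$ with the smallest value of $f$
\end{algorithmic}
\end{algorithm}

For fixed $k$ and $\delta$, the number $T$ is constant and $Q$ is
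polynomial in $n$. There are at most $(Q+1)^k$ grid points. Each round
takes time polynomial in $n$ and in the bit length of $\rho$ and the
earlier outputs. Since there are constantly many rounds, all bit lengths
and the total running time are polynomial in $n$.

\section{Approximation analysis}
\label{sec:analysis}

We first bound the $\rho$-weighted satisfaction of $\chain(\rho)$. The
bound improves when fewer players have positive weight. A fixed-point
argument then supplies weights for which every player meets the bound.
Finally we pass from those weights to a grid point.

\subsection{Properties needed for the bound}
\label{sec:properties}

Fix $\rho\in\Delta_k$ and let $\bx=\chain(\rho)$.

\paragraph{$\sd$: one inequality for every comparison profile.}
All coordinates lie in $[0,1]$, so
$\langle\by_t,\bb-\by_t\rangle\le n$. By~\eqref{eq:selfdual},
\begin{equation}
 \forall t\in[T],\ \forall\bb\in X,\quad \Phi_t(\by_t,\bb)\le\mu n.
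 \label{eq:certificate}
\end{equation}

\paragraph{$\chain$: independent draws of a round.}
Let $\tau^1,\ldots,\tau^k$ be independent, with
\[
 \Pr[\tau^j=0]=1-w_j,\qquad \Pr[\tau^j=t]=w_j/T\quad(t\in[T]).
\]
Write $\by_\tau$ for the random profile in which player $j$ uses
$y^j_{\tau^j}$. Then $p_t^j=\E[\one\{\tau^j\le t\}\,y^j_{\tau^j}]$.
Multilinearity and independence give
\[
 u_i(\bx)=\E\,u_i(\by_\tau),\qquad
 \ell_i(b^i,\bx^{-i})=\E\,\ell_i(b^i,\by_\tau^{-i}).
\]
Let $A_0^i$ be the event that every opponent of $i$ draws $0$. For
$s\in[T]$, let $A_s^i$ be the event that exactly one opponent draws $s$
and all other opponents draw less. For fixed $i$, these events are
disjoint and independent of $\tau^i$. Put
\[
 c_s=\sum_i\rho_iw_i\Pr[A_s^i]\qquad(0\le s\le T).
\]
Expanding the prefixes in~\eqref{eq:L} shows that
\begin{equation}
 \begin{aligned}
 L_0(\bb)&=\sum_i\rho_iw_i\,
    \E\bigl[\one_{A_0^i}\,\ell_i(b^i,\by_\tau^{-i})\bigr],\\
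 L_s(\bb,\by_s)&=\sum_i\rho_iw_i\,
    \E\bigl[\one_{A_s^i}\,\ell_i(b^i,\by_\tau^{-i})\bigr].
 \end{aligned}
 \label{eq:L-events}
\end{equation}
The same expansion describes $L_s(\bb,\bz)$, with the opponent who drew
$s$ using her component of $\bz$ instead. Since $u_i+\ell_i=1$ on $X$,
replacing $\ell_i$ by $u_i$ in~\eqref{eq:L} gives $c_0-L_0(\bb)$ and
$c_s-L_s(\bb,\bz)$. In particular,
\begin{equation}
 0\le L_s(\bb,\bz)\le c_s.
 \label{eq:L-range}
\end{equation}

\subsection{From the certificates to a weighted bound}
\label{sec:weighted}

Define
\[
 a_s=2\left(1-\frac sT\right),\qquad
 N=\frac1T\sum_{t=1}^TW_{t-1}(\by_t).
\]
The first lemma shows that $N$ accounts for the losses of the two players
with the latest draws. The second bounds $N$ by losses of an arbitrary
comparison profile.

\begin{lemma}[Payoffs of the two latest players]
\label{lem:payoff}
We have $\sum_i\rho_iu_i(\bx)\ge c_0+\sum_{s=1}^Ta_sc_s-N$.
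\end{lemma}
\begin{proof}
Payoffs are nonnegative, so we may restrict $\E\,u_i(\by_\tau)$ to any
family of disjoint events. We use two kinds.

For $0\le s<t\le T$, take the event that $\tau^i=t$ and $A_s^i$ occurs.
Summed over $i$ with weights $\rho_i$, it contributes
\[
 \frac{c_0-L_0(\by_t)}T\quad\text{if }s=0,\qquad
 \frac{c_s-L_s(\by_t,\by_s)}T\quad\text{if }s\ge1.
\]
For $1\le s<t\le T$, take the event that $\tau^i=s$, one opponent draws
$t$, and all other opponents draw less than $s$. Its weighted
contribution is
\[
 \sum_i\rho_i\frac{w_i}T\sum_{j\ne i}\frac{w_j}T\,
    u_i(y_s^i,y_t^j,\bp_{s-1}^{-ij})
 =\frac{c_s-L_s(\by_s,\by_t)}T.
\]
Player $i$ has the strictly largest draw in events of the first kind,
but not in those of the second. Within each kind, the draws determine
$s$ and $t$. The events are therefore disjoint.

Now sum over $s<t$. The term $c_0/T$ occurs $T$ times, and $c_s/T$
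occurs $2(T-s)$ times for $s\ge1$. By~\eqref{eq:W}, the loss terms with
a given $t$ add up to $W_{t-1}(\by_t)/T$.
\end{proof}

\begin{lemma}[Instantiating all rounds at one profile]
\label{lem:instantiation}
For every $\bb\in X$,
\[
 N\le L_0(\bb)+\sum_{s=1}^Ta_sL_s(\bb,\by_s)+\mu n.
\]
\end{lemma}
\begin{proof}
Average~\eqref{eq:certificate} over $t\in[T]$ with the same $\bb$.
By~\eqref{eq:Phi}, this gives
\[
 \sum_{s=1}^T\frac{a_s}2\bigl[L_s(\by_s,\bb)-L_s(\bb,\by_s)\bigr]
 +N-\frac1T\sum_{t=1}^TW_{t-1}(\bb)\le\mu n.
\]
Round $s\ge1$ appears in $W_{t-1}$ for exactly $T-s$ values of $t$, so
\[
 \frac1T\sum_{t=1}^TW_{t-1}(\bb)=L_0(\bb)+
 \sum_{s=1}^T\frac{a_s}2\bigl[L_s(\bb,\by_s)+L_s(\by_s,\bb)\bigr].
\]
Substitute this identity into the inequality. The terms $L_s(\by_s,\bb)$
cancel, and the claim remains.
\end{proof}

To state the weighted bound, define
\begin{equation}
 \gamma_m=2\int_{1/2}^1r^{m-1}\,dr=\frac2m\bigl(1-2^{-m}\bigr).
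 \label{eq:gamma}
\end{equation}
The integral shows that $\gamma_m$ decreases with $m$.

\begin{proposition}[Weighted satisfaction]
\label{prop:weighted}
If $\rho\in\Delta_k$ has $m$ positive entries, then
\[
 \sum_i\rho_ih_i(\chain(\rho))\ge\gamma_m-\frac{3\delta}4.
\]
\end{proposition}
\begin{proof}
Let $b^i$ be a best response to $\bx^{-i}$ for each $i$. Losses are
nonnegative, $w_i\le1$, and the events $A_s^i$ are disjoint. Hence
\eqref{eq:L-events} gives
\[
 \sum_i\rho_i\ell_i(b^i,\bx^{-i})\ge L_0(\bb)+\sum_{s=1}^TL_s(\bb,\by_s).
\]
Add Lemma~\ref{lem:payoff} and apply Lemma~\ref{lem:instantiation} to
this $\bb$. By~\eqref{eq:satisfaction},
\[
 \sum_i\rho_ih_i(\bx)\ge
 c_0+\sum_{s=1}^T\bigl[a_sc_s+(1-a_s)L_s(\bb,\by_s)\bigr]-\mu n.
\]
By~\eqref{eq:L-range}, the bracket is at least $a_sc_s$ when $a_s\le1$,
and at least $c_s$ when $a_s>1$. With $\varphi(r)=\min\{1,2(1-r)\}$, we
obtain
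\begin{equation}
 \sum_i\rho_ih_i(\bx)\ge
 \sum_i\rho_iw_i\sum_{s=0}^T\varphi(s/T)\Pr[A_s^i]-\mu n.
 \label{eq:phi-bound}
\end{equation}

Fix $i\in\supp(\rho)$ and let $M=\max_{j\ne i}\tau^j$. The event $A_M^i$
occurs unless two opponents draw the same positive round, which has
probability at most $\binom{k-1}2/T$. The inner sum
in~\eqref{eq:phi-bound} is thus at least
$\E\,\varphi(M/T)-\binom{k-1}2/T$.

Opponents outside $\supp(\rho)$ always draw $0$. For each of the other
$m-1$ opponents, take an independent uniform $R^j\in[0,1]$, and set
$\tau^j=\lceil TR^j\rceil$ with probability $w_j$ and $\tau^j=0$
otherwise. Then $M/T\le R+1/T$, where $R=\max_jR^j$, with $R=0$ if
$m=1$. The function $\varphi$ is nonincreasing and $2$-Lipschitz, and
$\varphi(R)=2\int_{1/2}^1\one\{R\le r\}\,dr$. Therefore
\[
 \E\,\varphi(M/T)\ge\E\,\varphi(R)-\frac2T=\gamma_m-\frac2T.
\]
So the inner sum is at least $\gamma_m-k^2/T$.
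Since $w_i=1$ whenever $\rho_i\ge\eta$, we have
$1-k\eta\le\sum_i\rho_iw_i\le1$. As $\gamma_m\le1$, the right side
of~\eqref{eq:phi-bound} is at least $\gamma_m-k\eta-k^2/T-\mu n$.
Each of the three errors is at most $\delta/4$ by~\eqref{eq:parameters}.
\end{proof}

\subsection{From the weighted bound to every player}
\label{sec:fixed-point}

We next choose weights that are supported on the least satisfied
players. This requires continuity of $\chain$. The following
quantitative form is proved in Appendix~\ref{app:continuity}.

\begin{lemma}[Dependence on the weights]
\label{lem:continuity}
If $\rho,\rho'\in\Delta_k$ satisfy $\|\rho-\rho'\|_\infty\le\eta$, then
for every $i$,
\[
 |h_i(\chain(\rho))-h_i(\chain(\rho'))|\le
 4kn\Lambda\left(\frac{\|\rho-\rho'\|_\infty}{\eta}\right)^{2^{-T}}.
\]
\end{lemma}

\begin{proposition}[Balanced weights]
\label{prop:balanced}
There is $\rho^*\in\Delta_k$ such that $v=\min_ih_i(\chain(\rho^*))$
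satisfies $v\ge\gamma_k-3\delta/4$. If the payoffs sum to at least two at
every leaf, then $v\ge2/k-3\delta/4$.
\end{proposition}
\begin{proof}
Map each $\rho\in\Delta_k$ to the set of $\rho'\in\Delta_k$ that minimize
$\sum_i\rho'_ih_i(\chain(\rho))$. This set is nonempty and convex, and
the map has a closed graph by Lemma~\ref{lem:continuity}. Kakutani's
theorem~\cite{kakutani1941} gives a fixed point $\rho^*$. Write
$\bx^*=\chain(\rho^*)$ and $m=|\supp(\rho^*)|$. Every
$i\in\supp(\rho^*)$ has $h_i(\bx^*)=v$. Proposition~\ref{prop:weighted}
now gives
\[
 v=\sum_i\rho_i^*h_i(\bx^*)\ge\gamma_m-\frac{3\delta}4
   \ge\gamma_k-\frac{3\delta}4.
\]

Suppose that the payoffs always sum to at least two. If $m=k$, all
players have satisfaction $v$. Since $h_i\ge u_i$,
\[
 kv=\sum_ih_i(\bx^*)\ge\sum_iu_i(\bx^*)\ge2.
\]
If $m\le k-1$, then $\gamma_m\ge\gamma_{k-1}\ge2/k$. The last inequality
is equivalent to $2^{k-1}\ge k$.
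\end{proof}

\subsection{Restoring the grid error}
\label{sec:grid-error}

Round $\rho^*$ to a grid point $\rho$ with
$\|\rho-\rho^*\|_\infty\le1/Q$. By Lemma~\ref{lem:continuity}
and~\eqref{eq:grid}, each satisfaction changes by at most
\[
 4kn\Lambda\cdot\frac{\delta}{16kn\Lambda}=\frac\delta4.
\]
Algorithm~\ref{alg:main} returns a profile at least as good as
$\chain(\rho)$, so $f(\bx_{\mathrm{out}})\le1-v+\delta/4$.
Proposition~\ref{prop:balanced} gives
\[
 f(\bx_{\mathrm{out}})\le1-\gamma_k+\delta
   =1-\frac2k+\frac{2^{1-k}}k+\delta
\]
for every game, and $f(\bx_{\mathrm{out}})\le1-2/k+\delta$ when the
payoffs sum to at least two. Together with the running-time bound in
Section~\ref{sec:complete}, this proves parts~(b) and~(c) of
Theorem~\ref{thm:main}.

\begin{remark}
Sections~\ref{sec:algorithm} and~\ref{sec:analysis} do not use $k\ge3$.
For two players, the bound in part~(c) reads $1/4+\delta$. We do not
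pursue the two-player constant, since the reduction below needs three
players.
\end{remark}

\section{The matching lower bound}
\label{sec:hardness}

We now prove Theorem~\ref{thm:main}(a). Each triple of players holds a
contest that eliminates one member, so at most two players survive.
We show that every player can survive almost surely by deviating, unless
the profile reveals a solution of a $\PPAD$-hard problem.

\subsection{The source problem}
\label{sec:source}

A two-action \emph{polymatrix game} has one agent at each vertex of a
graph. Each agent chooses an action in $\{0,1\}$, and her payoff is a sum
of terms, each depending on her own action and that of one neighbor.
A mixed profile is a vector $q\in[0,1]^V$ of probabilities of action $1$.
Hardness for some constant error is due to
Rubinstein~\cite{rubinstein2018}. We use the following explicit version.

\begin{theorem}[Deligkas, Fearnley, Hollender, and Melissourgos~\cite{dfhm2024}]
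\label{thm:polymatrix}
It is $\PPAD$-hard to find a $1/20$-NE of a two-action polymatrix game on
a bipartite graph of maximum degree three, with each agent's total payoff
in $[0,1]$.
\end{theorem}

Fix such a game, with sides $V_1,V_2$ and $V=V_1\cup V_2$. Isolated
agents can be solved separately, so assume there are none. For an agent
$v$, the payoff of action $1$ minus the payoff of action $0$ is affine in
her neighbors' probabilities. Write it as
\[
 D_v(q)=\alpha_v+\sum_{v'\sim v}\beta_{vv'}(2q_{v'}-1).
\]
Since $|D_v|\le1$ at every pure profile,
$|\alpha_v|+\sum_{v'}|\beta_{vv'}|\le1$. The regret of $v$ is
$\max_{a\in\{0,1\}}(a-q_v)D_v(q)$. For a neighbor $v'$ and an action
$a\in\{0,1\}$, define
\[
 G_{vv'}(a)=\tfrac13\bigl[\alpha_v+\deg(v)\,\beta_{vv'}(2a-1)\bigr]\in[-1,1].
\]
If $v'$ is a uniformly random neighbor of $v$, and $a_{v'}$ equals $1$
with probability $q_{v'}$, then
\begin{equation}
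 \E\,G_{vv'}(a_{v'})=D_v(q)/3.
 \label{eq:unbiased}
\end{equation}

\subsection{The elimination game}
\label{sec:construction}

Given $\epsilon<1-2/k$, choose a constant integer $H$ such that
\begin{equation}
 \theta=\binom{k-1}2e^{-H/21600}<1-\frac2k-\epsilon.
 \label{eq:H}
\end{equation}

\paragraph{One round.}
A round involves three players. One is the \emph{kibitzer}. Of the other
two, the player with the smaller index holds $V_1$ and the other holds
$V_2$. Following~\cite{peng2024}, the round has four steps.
\begin{enumerate}
\item The kibitzer privately chooses a vertex $v\in V$ and an action
$\hat a\in\{0,1\}$.
\item Chance privately chooses a uniformly random neighbor $v'$ of $v$.
\item Each of the other two players learns the endpoint of $\{v,v'\}$ on
her own side, and nothing else. They simultaneously choose actions
$a_v,a_{v'}$ for these endpoints.
\item The tuple $(v,\hat a,v',a_v,a_{v'})$ is announced to all $k$
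players. The holder of $v$ transfers $(\hat a-a_v)G_{vv'}(a_{v'})$
points to the kibitzer.
\end{enumerate}
A transfer lies in $[-1,1]$. Points are used only to rank the players.

\paragraph{One contest.}
A contest among three players has $3H$ rounds, with each player acting as
kibitzer in $H$ of them in a fixed order. Scores start at zero and always
sum to zero. The player with the lowest final score \emph{loses} the
contest, with ties broken by index. In particular, a player with a
positive final score does not lose.

\paragraph{The whole game.}
The $\binom k3$ triples hold their contests one after another. Every
contest is played, whatever the earlier results. A player
\emph{survives} if she loses none. Any three players met in some contest,
so there are at most two survivors. The winners are the survivors,
supplemented by the non-survivors of smallest index until there are
exactly two. Winners receive $1$ and the others receive $0$.

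Let $\kappa$ denote the list of announcements before a round. The
kibitzer's information set is $\kappa$. The information set of either
other player is a pair $(\kappa,v)$ with $v$ on her side. All earlier
observations and actions are recorded in $\kappa$, so the game has
perfect recall. A round has at most $24|V|$ outcomes, and the number of
rounds is the constant $3H\binom k3$. The tree can therefore be
constructed in polynomial time.

\subsection{Recovering a solution}
\label{sec:recovery}

Fix a profile $\bx$ of behavior strategies. For each history $\kappa$
that precedes a round, define $q^\kappa\in[0,1]^V$ as follows: $q_v^\kappa$
is the probability with which the holder of $v$ plays $1$ at the
information set $(\kappa,v)$. There are polynomially many such vectors.
The recovery procedure tests each of them and returns one that is a
$1/20$-NE of the polymatrix game.

\begin{lemma}[Deviating when recovery fails]
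\label{lem:deviation}
If no $q^\kappa$ is a $1/20$-NE, then every player $i$ has a strategy
with expected payoff at least $1-\theta$ against $\bx^{-i}$.
\end{lemma}
\begin{proof}
We define the deviation at each history $\kappa$ and bound the expected
change in $i$'s score conditional on $\kappa$.

Suppose that $i$ is the kibitzer. Then $q^\kappa$ is determined by the
other two players' strategies. She chooses an agent $v$ whose regret
under $q^\kappa$ exceeds $1/20$, together with a best response $\hat a$
of that agent. Given $\kappa,v,v'$, the actions $a_v$ and $a_{v'}$ are
independent, with means $q^\kappa_v$ and $q^\kappa_{v'}$.
By~\eqref{eq:unbiased}, her expected gain is
\[
 (\hat a-q_v^\kappa)D_v(q^\kappa)/3>1/60.
\]

Suppose that $i$ holds one side. At $(\kappa,v)$ she plays
$a_v^*=1$ if $D_v(q^\kappa)\ge0$, and $a_v^*=0$ otherwise. The graph is
bipartite, so $D_v(q^\kappa)$ depends only on the strategy of the player
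holding the other side. Condition also on the kibitzer's choice
$(v,\hat a)$. If $v$ is on the other side, $i$'s score does not change.
If $v$ is on her side, her expected gain is
\[
 (a_v^*-\hat a)D_v(q^\kappa)/3\ge0.
\]

Consider a contest containing $i$. Along every play, the conditional
expectations of her $3H$ score changes sum to at least $H/60$. Each
change lies in $[-1,1]$. The Azuma--Hoeffding
inequality~\cite{hoeffding1963} therefore gives
\[
 \Pr[\text{her final score is at most }0]
 \le\exp\left(-\frac{2(H/60)^2}{3H\cdot2^2}\right)=e^{-H/21600}.
\]
She takes part in $\binom{k-1}2$ contests. With probability at least
$1-\theta$, all her final scores are positive. She then survives and
receives $1$.
\end{proof}

The payoffs always sum to two, so some player $i$ has $u_i(\bx)\le2/k$.
If recovery fails, Lemma~\ref{lem:deviation} and~\eqref{eq:H} give
\[
 f_i(\bx)\ge1-\theta-\frac2k>\epsilon.
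\]
Hence recovery succeeds on every $\epsilon$-NE. By
Theorem~\ref{thm:polymatrix}, finding an $\epsilon$-NE is $\PPAD$-hard.
This completes the proof of Theorem~\ref{thm:main}.

\section{Discussion}
\label{sec:discussion}

The number two enters both bounds for the same reason. Interactions
between two unfrozen players are bilinear, so LP duality can control
them. Among three players, the kibitzer game already encodes a
$\PPAD$-hard problem. Our algorithm uses only multilinear payoffs over
explicitly described polytopes, and part~(a) shows that no method of this
generality can raise the coefficient, unless $\PPAD$ is easy.

For unrestricted games, the gap $2^{1-k}/k$ remains. In the analysis it
comes from the event that all opponents draw from the first half of the
chain. We do not know whether it can be removed. We have also made no
attempt to lower the degree of the running time, which is very large.

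The main open problem is the optimal coefficient for payoff tables.
Our reduction does not address it, because the normal form of the
elimination game has exponential size. Tables admit quasi-polynomial
algorithms for every fixed $k$ and $\epsilon$~\cite{lipton2003}, so a
lower bound would need an assumption such as the exponential-time
hypothesis for $\PPAD$.

\appendix

\section{The self-dual block}
\label{app:selfdual}

This appendix proves Lemma~\ref{lem:selfdual}.

\paragraph{Existence.}
Let $F(\by,\bb)=\Phi(\by,\bb)+\mu\langle\by,\by-\bb\rangle$. This function
is continuous, convex in $\by$, and affine in $\bb$. Also
$F(\bb,\bb)=0$. The minimax theorem gives
\[
 \min_{\by\in X}\max_{\bb\in X}F(\by,\bb)
 =\max_{\bb\in X}\min_{\by\in X}F(\by,\bb)\le0.
\]
Every minimizer of the left side satisfies~\eqref{eq:selfdual}.

\paragraph{Stability and uniqueness.}
Let $\by$ and $\by'$ satisfy~\eqref{eq:selfdual} for $\Phi$ and $\Phi'$,
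respectively. Instantiate each inequality at the other point and add:
\[
 \Phi(\by,\by')+\Phi'(\by',\by)\le-\mu\|\by-\by'\|_2^2.
\]
Since $\Phi'(\by',\by)=-\Phi'(\by,\by')$, this
proves~\eqref{eq:stability}. Taking $\Phi'=\Phi$ proves uniqueness.

\paragraph{Computation.}
We can write
\[
 F(\by,\bb)=\mu\|\by\|_2^2+a^{\mathsf T}\by+
     \langle S^{\mathsf T}\by-a-\mu\by,\ \bb\rangle.
\]
Apply LP duality to the maximum over $X=\{\bb\ge0:B\bb=g\}$.
Minimizing $\max_{\bb}F(\by,\bb)$ becomes the convex quadratic program
\[
 \begin{aligned}
 \operatorname*{minimize}_{\by,\,\nu}\quad
    &\mu\|\by\|_2^2+a^{\mathsf T}\by+g^{\mathsf T}\nu\\
 \text{subject to}\quad
    &\by\in X,\qquad B^{\mathsf T}\nu\ge S^{\mathsf T}\by-a-\mu\by.
 \end{aligned}
\]
A convex quadratic program with rational data and a finite optimum can be
solved exactly in polynomial time~\cite{kozlov1980}. \qed

\section{Dependence on the weights}
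\label{app:continuity}

This appendix proves Lemma~\ref{lem:continuity}. Mark the quantities of
the run on $\rho'$ with primes, and define
\[
 e_0=\|\rho-\rho'\|_\infty/\eta\le1,\qquad
 e_t=\max\{e_{t-1},\|\by_t-\by_t'\|_\infty\}.
\]
Then $|\rho_j-\rho_j'|\le e_0$ and $|w_j-w_j'|\le e_0$.
By~\eqref{eq:prefix},
\[
 p_s^j-p_s^{j\prime}=(w_j-w_j')\Bigl(\frac1T\sum_{r=1}^sy_r^j-y_0^j\Bigr)
   +\frac{w_j'}T\sum_{r=1}^s(y_r^j-y_r^{j\prime}),
\]
so $\|\bp_s-\bp_s'\|_\infty\le2e_s$. All prefix coordinates lie in
$[0,1]$.

Fix $t\in[T]$ and $\by,\bb\in X$, and write $e=e_{t-1}$. Counting the
factor $T-t$ as a multiplicity, $\Phi_t(\by,\bb)$ is a signed sum of at
most $4T$ evaluations of $L_1,\ldots,L_t$ and two evaluations of $L_0$.

By~\eqref{eq:payoffs} and~\eqref{eq:L}, an evaluation of $L_s$ with
$s\ge1$ is $1/T$ times a sum of at most $k^2n$ products of numbers in
$[0,1]$. Between the two runs, the factors $\rho_i,w_i,w_j$ each change
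by at most $e$. At most one factor comes from an earlier output used as
an argument, and it changes by at most $e$. The $k-2$ prefix factors each
change by at most $2e$. Each product thus changes by at most $2ke$, and
the evaluation by at most $2k^3ne/T$.
Similarly, an evaluation of $L_0$ is a sum of at most $kn$ products and
changes by at most $2k^2ne$. Consequently,
\[
 \max_{X\times X}|\Phi_t-\Phi_t'|\le12k^3n\,e_{t-1}.
\]
Inequality~\eqref{eq:stability} now gives
$\|\by_t-\by_t'\|_\infty\le\sqrt{\Lambda e_{t-1}}$.
Since $e_0\le1\le\Lambda$, induction shows that
$e_t\le\sqrt{\Lambda e_{t-1}}\le\Lambda$ for every $t$. Hence
$e_T\le\Lambda e_0^{2^{-T}}$. Finally,~\eqref{eq:lipschitz} yields
\[
 |h_i(\bp_T)-h_i(\bp_T')|\le2kn\cdot2e_T\le4kn\Lambda e_0^{2^{-T}}.
\]
This is the claimed bound. \qed

\begin{thebibliography}{99}

\bibitem{nash1951}
John Nash.
\newblock Non-cooperative games.
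\newblock \emph{Annals of Mathematics}, 54(2):286--295, 1951.

\bibitem{daskalakis2009}
Constantinos Daskalakis, Paul W. Goldberg, and Christos H. Papadimitriou.
\newblock The complexity of computing a Nash equilibrium.
\newblock \emph{SIAM Journal on Computing}, 39(1):195--259, 2009.

\bibitem{chen2009}
Xi Chen, Xiaotie Deng, and Shang-Hua Teng.
\newblock Settling the complexity of computing two-player Nash equilibria.
\newblock \emph{Journal of the ACM}, 56(3):14:1--14:57, 2009.

\bibitem{ts2008}
Haralampos Tsaknakis and Paul G. Spirakis.
\newblock An optimization approach for approximate Nash equilibria.
\newblock \emph{Internet Mathematics}, 5(4):365--382, 2008.

\bibitem{dfm2023}
Argyrios Deligkas, Michail Fasoulakis, and Evangelos Markakis.
\newblock A polynomial-time algorithm for 1/3-approximate Nash equilibria
in bimatrix games.
\newblock \emph{ACM Transactions on Algorithms}, 19(4):31:1--31:17, 2023.

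\bibitem{lili2026}
Dongchen Li and Hanyu Li.
\newblock A simple algorithm breaking the $1/3$ barrier for approximate
Nash equilibria in bimatrix games.
\newblock arXiv:2610.05317, 2026.

\bibitem{bgr2008}
Patrick Briest, Paul W. Goldberg, and Heiko R\"oglin.
\newblock Approximate equilibria in games with few players.
\newblock arXiv:0804.4524, 2008.

\bibitem{hemon2008}
S\'ebastien H\'emon, Michel de Rougemont, and Miklos Santha.
\newblock Approximate Nash equilibria for multi-player games.
\newblock In \emph{Proceedings of SAGT}, pages 267--278, 2008.

\bibitem{legone2026}
Hanyu Li, Dongchen Li, and Xiaotie Deng.
\newblock Discovering expert-level Nash equilibrium algorithms with large
language models.
\newblock \emph{Nature Communications}, 17:7168, 2026.

\bibitem{tang2026}
Jinqi Tang, Shihong Ding, and Cong Fang.
\newblock Breaking the one-player extension barrier: History-aware repair
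for multiplayer approximate Nash equilibria.
\newblock arXiv:2611.06076, 2026.

\bibitem{dfss2017}
Argyrios Deligkas, John Fearnley, Rahul Savani, and Paul Spirakis.
\newblock Computing approximate Nash equilibria in polymatrix games.
\newblock \emph{Algorithmica}, 77(2):487--514, 2017.

\bibitem{deng2026}
Xiaotie Deng, Ningyuan Li, Zihe Wang, and Jie Zhang.
\newblock Hardness amplification for approximate Nash equilibrium with
constantly many players.
\newblock arXiv:2610.25608, 2026.

\bibitem{rubinstein2016}
Aviad Rubinstein.
\newblock Settling the complexity of computing approximate two-player Nash
equilibria.
\newblock In \emph{Proceedings of FOCS}, pages 258--265, 2016.

\bibitem{conitzer2009}
Vincent Conitzer.
\newblock Approximation guarantees for fictitious play.
\newblock In \emph{Proceedings of the 47th Allerton Conference on
Communication, Control, and Computing}, 2009.

\bibitem{bbm2010}
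Hartwig Bosse, Jaroslaw Byrka, and Evangelos Markakis.
\newblock New algorithms for approximate Nash equilibria in bimatrix games.
\newblock \emph{Theoretical Computer Science}, 411(1):164--173, 2010.

\bibitem{negishi1960}
Takashi Negishi.
\newblock Welfare economics and existence of an equilibrium for a
competitive economy.
\newblock \emph{Metroeconomica}, 12:92--97, 1960.

\bibitem{borgs2010}
Christian Borgs, Jennifer Chayes, Nicole Immorlica, Adam Tauman Kalai,
Vahab Mirrokni, and Christos Papadimitriou.
\newblock The myth of the folk theorem.
\newblock \emph{Games and Economic Behavior}, 70(1):34--43, 2010.

\bibitem{foster2023}
Dylan J. Foster, Noah Golowich, and Sham M. Kakade.
\newblock Hardness of independent learning and sparse equilibrium
computation in Markov games.
\newblock In \emph{Proceedings of ICML}, 2023. arXiv:2303.12287.

\bibitem{aksz2024}
Ioannis Anagnostides, Alkis Kalavasis, Tuomas Sandholm, and Manolis
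Zampetakis.
\newblock On the complexity of computing sparse equilibria and lower
bounds for no-regret learning in games.
\newblock In \emph{Proceedings of ITCS}, 2024. arXiv:2311.14869.

\bibitem{peng2024}
Binghui Peng and Aviad Rubinstein.
\newblock The complexity of approximate (coarse) correlated equilibrium
for incomplete information games.
\newblock In \emph{Proceedings of COLT}, 2024. arXiv:2406.02357.

\bibitem{feder2007}
Tom\'as Feder, Hamid Nazerzadeh, and Amin Saberi.
\newblock Approximating Nash equilibria using small-support strategies.
\newblock In \emph{Proceedings of EC}, pages 352--354, 2007.

\bibitem{vonstengel1996}
Bernhard von Stengel.
\newblock Efficient computation of behavior strategies.
\newblock \emph{Games and Economic Behavior}, 14(2):220--246, 1996.

\bibitem{kmvs1996}
Daphne Koller, Nimrod Megiddo, and Bernhard von Stengel.
\newblock Efficient computation of equilibria for extensive two-person
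games.
\newblock \emph{Games and Economic Behavior}, 14(2):247--259, 1996.

\bibitem{automating2025}
Xiaotie Deng, Dongchen Li, and Hanyu Li.
\newblock Automating approximation analysis for Nash equilibria algorithms
in two-player games.
\newblock \emph{Information and Computation}, 307:105362, 2025.

\bibitem{kakutani1941}
Shizuo Kakutani.
\newblock A generalization of Brouwer's fixed point theorem.
\newblock \emph{Duke Mathematical Journal}, 8(3):457--459, 1941.

\bibitem{rubinstein2018}
Aviad Rubinstein.
\newblock Inapproximability of Nash equilibrium.
\newblock \emph{SIAM Journal on Computing}, 47(3):917--959, 2018.

\bibitem{dfhm2024}
Argyrios Deligkas, John Fearnley, Alexandros Hollender, and Themistoklis
Melissourgos.
\newblock Pure-Circuit: Tight inapproximability for PPAD.
\newblock \emph{Journal of the ACM}, 71(5), 2024. Theorem~4.4.

\bibitem{hoeffding1963}
Wassily Hoeffding.
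\newblock Probability inequalities for sums of bounded random variables.
\newblock \emph{Journal of the American Statistical Association},
58(301):13--30, 1963.

\bibitem{lipton2003}
Richard J. Lipton, Evangelos Markakis, and Aranyak Mehta.
\newblock Playing large games using simple strategies.
\newblock In \emph{Proceedings of EC}, pages 36--41, 2003.

\bibitem{kozlov1980}
M. K. Kozlov, S. P. Tarasov, and L. G. Khachiyan.
\newblock The polynomial solvability of convex quadratic programming.
\newblock \emph{USSR Computational Mathematics and Mathematical Physics},
20(5):223--228, 1980.

\end{thebibliography}
\end{document}
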